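# On the rate of the minimum Wasserstein estimator for multivariate data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernton, Jacob, Gerber and Robert obtained the asymptotic distribution of the minimum Wasserstein estimator for univariate data, and asked what happens in dimension $d>1$. We show that the answer depends on the order $p$ of the distance. For $p=2$ we find the limit in every dimension, allowing for misspecification. The estimator is $\sqrt n$-consistent up to dimension four, where a bias appears, and beyond that its error is an explicit multiple of $n^{-2/d}$ to first order. For every other $p\ge1$ and $d\ge3$, the worst-case error over location models with densities bounded above and below is of exact order $n^{-1/d}$, although the error in a fixed regular model is $o_{\mathbb P}(n^{-1/d})$. On the way we prove, for all $p$, the conjectured exact asymptotics of the Wasserstein distance between a distribution and its empirical version.

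## 1 Introduction

The minimum Wasserstein estimator (MWE) selects the member of a parametric model that is closest to the empirical distribution in the $p$-Wasserstein distance (Bassetti et al., 2006). Bernton et al. (2019) proved its consistency under weak conditions, and found the limit of $\sqrt n(\hat\theta_n-\theta_\star)$ when $d=p=1$. They left multivariate data open. They conjectured that the rate deteriorates with the dimension $d$ of the data, and suggested a bias of order $n^{-1/d}$.

We confirm the conjecture. The suggested exponent turns out to be right in the worst case, for every order except $p=2$.

| Order | Dimension | Error of the MWE |
|---|---|---|
| $p=2$ | $d\le3$ | $n^{-1/2}$, centered Normal limit |
| $p=2$ | $d=4$ | $n^{-1/2}$, Normal limit with explicit mean |
| $p=2$ | $d\ge5$ | $n^{-2/d}$, explicit deterministic limit |
| any $p\geq 1$, fixed model | $d\ge3$ | $o_{\mathbb P}(n^{-1/d})$ |
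| $p\ne2$, worst case | $d\ge3$ | exactly of order $n^{-1/d}$ |

Earlier limit theorems for such estimators concern univariate data (e.g. Amari and Matsuda, 2022), or use a sliced or smoothed distance, which changes the estimator (Nadjahi et al., 2019; Goldfeld et al., 2024). García Trillos et al. (2025) study the sensitivity of the MWE of order two, under conditions that they describe as hard to verify for $d\ge2$.

The closest results concern empirical quadratic transport between smooth distributions. González-Sanz et al. (2026) prove a central limit theorem for the potentials when $d\le3$, and the rate $n^{-2/d}$ up to logarithms when $d\ge4$. Kono (2026) proves central limit theorems for functionals of the map when $d\le3$. Our first row is close to these results, though it requires no density. To our knowledge the other rows are new. They draw on the theory of random matching, in particular Goldman et al. (2024) and Huesmann and Wachtel (2026).

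Section 2 states the results, Section 3 works out examples, and Section 4 lists what remains open. All proofs are in the Appendix.

### 1.1 Notation

The observations $y_1,\dots,y_n\in\mathbb R^d$ are i.i.d. from $\mu_\star$, which has a finite $p$-th moment, and $\hat\mu_n$ is their empirical distribution. We write $f$ for the density of the absolutely continuous part of $\mu_\star$. Integrals of powers of $f$ are taken over $\{f>0\}$. The model is $\{\mu_\theta:\theta\in\mathcal H\}$ with $\mathcal H\subset\mathbb R^{d_\theta}$. For measures of equal mass,
$$\mathcal W_p^p(\mu,\nu)=\min_\pi\int|x-y|^p\,d\pi,$$
where $\pi$ ranges over their couplings and $|\cdot|$ is the Euclidean norm. We set $W_n=\mathcal W_p(\hat\mu_n,\mu_\star)$. Constants $c,C>0$ do not depend on $n$ and may change between lines.

### 1.2 Minimum Wasserstein estimation

The MWE $\hat\theta_n$ is any measurable minimizer of $\theta\mapsto\mathcal W_p(\hat\mu_n,\mu_\theta)$; see Bernton et al. (2019) for existence and measurability. The estimand $\theta_\star$ minimizes $\theta\mapsto\mathcal W_p(\mu_\star,\mu_\theta)$. If the model is well-specified, that is $\mu_\star=\mu_{\theta_\star}$, the triangle inequality gives
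$$\mathcal W_p(\mu_{\hat\theta_n},\mu_\star)\le2W_n.\tag{1}$$
For $d\ge3$ this typically yields the rate $n^{-1/d}$. The question is whether (1) can be improved.

## 2 Theoretical results

Informally, the optimal plan from $\mu_\star$ to $\hat\mu_n$ moves mass by about $n^{-1/d}$, and these displacements $z$ nearly average to zero. The gradient of the objective is an average of $|z|^{p-2}z$. For $p=2$ it inherits the cancellation, and only a term of order $|z|^2$ survives. For other orders, cancellation requires a local symmetry of $\mu_\star$ at the scale $n^{-1/d}$. A fixed density acquires this symmetry as $n$ grows, but not uniformly over densities.

The following condition implies consistency, since the empirical and population objectives differ by at most $W_n\to0$.

**Assumption 2.1.** The point $\theta_\star$ is interior to $\mathcal H$, and $\inf_{|\theta-\theta_\star|\ge\varepsilon}\mathcal W_p(\mu_\star,\mu_\theta)>\mathcal W_p(\mu_\star,\mu_{\theta_\star})$ for every $\varepsilon>0$.

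### 2.1 The estimator of order two

#### 2.1.1 Rate of convergence

Let $\mathcal Y$ be a closed convex set with non-empty interior that contains the support of $\mu_\star$, and fix $y_0\in\mathcal Y$. Let $\mathcal B$ be the space of $v\in C^2(\mathcal Y)$ for which
$$\|v\|=|v(y_0)|+|\nabla v(y_0)|+\sup_{\mathcal Y}\|D^2v\|$$
is finite. Write $M(\theta)=\frac12\mathcal W_2^2(\mu_\star,\mu_\theta)$.

**Assumption 2.2.** The distribution $\mu_\star$ has a finite fourth moment. For $\theta$ near $\theta_\star$, we have $\mu_\theta=(\nabla u_\theta)_\#\mu_\star$ with $u_\theta\in\mathcal B$. The potential $u=u_{\theta_\star}$ satisfies $D^2u\succeq aI$ for some $a>0$, and there is $\Phi\in\mathcal B^{d_\theta}$ with
$$\|u_{\theta_\star+h}-u-h\cdot\Phi\|=O(|h|^2).$$

**Assumption 2.3.** We have $M(\theta_\star+h)=M(\theta_\star)+\frac12h^\top Hh+o(|h|^2)$ with $H$ positive definite.

Assumption 2.2 takes the place of the differentiability of distribution functions used by Bernton et al. In a well-specified model one takes $u=|y|^2/2$. The expansion in Assumption 2.3 is then automatic, with $H_{ij}=\int\nabla\Phi_i\cdot\nabla\Phi_j\,d\mu_\star$. This is the Wasserstein information matrix of Li and Zhao (2023). Appendix D gives sufficient conditions. Let $\Sigma$ be the covariance matrix of $\Phi(y_1)$.

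**Theorem 2.1 (Rate for $p=2$).** Under Assumptions 2.1–2.3, in any dimension,
$$\hat\theta_n-\theta_\star=O_{\mathbb P}(n^{-1/2}+W_n^2).$$
If $W_n^2=o_{\mathbb P}(n^{-1/2})$, then $\sqrt n(\hat\theta_n-\theta_\star)\Rightarrow\mathcal N(0,H^{-1}\Sigma H^{-1})$.

Thus the distance $W_n$ enters squared, in contrast with (1). The data may be unbounded or supported on a set of lower dimension.

#### 2.1.2 Asymptotic distribution

The bias involves a constant from random matching. For $d\ge3$, let $\kappa_{p,d}\in(0,\infty)$ be the least mean $p$-cost per unit volume of a translation-equivariant coupling of Lebesgue measure and a unit Poisson process (Huesmann and Sturm, 2013).

**Assumption 2.4.** One of the following holds.

- (a) $d>2p$, and $\mu_\star$ has a finite moment of some order greater than $dp/(d-p)$.
- (b) $\mu_\star$ has a Hölder density, bounded away from zero, on a bounded convex domain.

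**Theorem 2.2 (Limit for $p=2$).** Suppose that Assumptions 2.1–2.4 hold. For $d\ge4$, define $b\in\mathbb R^{d_\theta}$ by
$$b_j=\frac{\kappa_{2,d}}{2d}\int(\det D^2u)^{1/d}\,\operatorname{tr}\big[(D^2u)^{-1}D^2\Phi_j\big]\,f^{1-2/d}\,dy.$$
Then
$$\begin{aligned}
d\le3:&\quad\sqrt n(\hat\theta_n-\theta_\star)\Rightarrow\mathcal N(0,\ H^{-1}\Sigma H^{-1}),\\
d=4:&\quad\sqrt n(\hat\theta_n-\theta_\star)\Rightarrow\mathcal N(-H^{-1}b,\ H^{-1}\Sigma H^{-1}),\\
d\ge5:&\quad n^{2/d}(\hat\theta_n-\theta_\star)\to-H^{-1}b\quad\text{in probability}.
\end{aligned}$$

For $d\ge5$, Assumption 2.4(a) already follows from Assumption 2.2, so nothing is required of $f$. In a well-specified model with densities $f_\theta$, the change of variables $f_\theta(\nabla u_\theta)\det D^2u_\theta=f$ gives
$$b=\frac{\kappa_{2,d}}4\,\nabla_\theta\!\int f_\theta^{1-2/d}\,dy\ \Big|_{\theta=\theta_\star}.$$
The MWE is therefore pulled toward distributions with smaller Rényi entropy of order $1-2/d$. The leading bias vanishes exactly when this entropy is stationary at $\theta_\star$.

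### 2.2 Estimators of other orders

#### 2.2.1 A fixed model

We first need the precise size of the objective at $\theta_\star$.

**Theorem 2.3 (Asymptotics of the distance).** Let $d\ge3$ and $p\ge1$. Under Assumption 2.4,
$$n^{p/d}\,\mathcal W_p^p(\hat\mu_n,\mu_\star)\to\kappa_{p,d}\int f^{1-p/d}\,dy\quad\text{in }L^1(\mathbb P).$$

Upper and lower bounds of this form, with two constants conjectured to be equal, go back to Dereich et al. (2013) and Barthe and Bordenave (2013). Goldman et al. (2024) proved equality for $p=2$. Huesmann and Wachtel (2026) identified the lower constant as $\kappa_{p,d}$ for all $p$, and left equality open for $p\ne2$. Lemma A.2 supplies the missing inequality.

**Assumption 2.5.** The model is well-specified and has densities $f_\theta$. As $\theta\to\theta_\star$, we have $f_\theta\to f$ in $L^1$ and $\mathcal W_1(\mu_\theta,\mu_\star)\ge c|\theta-\theta_\star|$.

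**Theorem 2.4 (Rate in a fixed model).** Let $d\ge3$ and $p\ge1$. Under Assumptions 2.1, 2.4 and 2.5,
$$\hat\theta_n-\theta_\star=o_{\mathbb P}(n^{-1/d}).$$

No differentiability in $\theta$ is needed.

#### 2.2.2 The worst case

One might hope that Theorem 2.1 extends to all orders. It does not, even in the location model $\mu_\theta=\mu(\cdot-\theta)$, $\theta\in\mathbb R^d$, with data drawn from $\mu$. For $p=2$ the MWE in this model is the sample mean minus the mean of $\mu$, so its error is of order $n^{-1/2}$. Let $\mathcal F_\Lambda$ be the set of distributions on $[0,1]^d$ with density between $1/\Lambda$ and $\Lambda$.

**Theorem 2.5 (Worst-case rate for $p\ne2$).** Let $d\ge3$, $p\ge1$ and $p\ne2$. In the location model, for any choice of minimizers:

1. If $\Lambda$ is large enough, then for all large $n$,
$$c\,n^{-1/d}\le\sup_{\mu\in\mathcal F_\Lambda}\mathbb E|\hat\theta_n|\le C\,n^{-1/d}.$$
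2. If $d>2p$, then for every sequence $\varepsilon_n\downarrow0$ there is a single distribution $\mu$ on $[0,1]^d$ with
$$\limsup_{n\to\infty}\ \mathbb P\big(|\hat\theta_n|\ge\varepsilon_nn^{-1/d}\big)=1.$$

Hence $p=2$ is the only order at which (1) can be improved uniformly. Both parts cover $p=1$ in every dimension $d\ge3$. The distribution in part 2 is not claimed to have a density.

## 3 Illustrations

### 3.1 A location-scale family

Let $p=2$, and let $\mu_{(m,\sigma)}$ be the law of $m+\sigma X$, where $X$ is centered with a density $f$ and a finite fourth moment. Take $\theta_\star=(0,1)$. Then $\Phi(y)=(y,|y|^2/2)$, and for $d\ge5$,
$$n^{2/d}(\hat\sigma_n-1)\to-\frac{\kappa_{2,d}}{2\,\mathbb E|X|^2}\int f^{1-2/d}\,dy<0.$$
The scale is systematically underestimated. Any interval of length $O_{\mathbb P}(n^{-1/2})$ that contains $\hat\sigma_n$ has coverage tending to zero.

### 3.2 Anisotropic data fitted with an isotropic Normal model

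Let $p=2$, $\mu_\star=\mathcal N(0,S)$ with $S$ positive definite, and $\mu_\sigma=\mathcal N(0,\sigma^2I)$. Here $u_\sigma(y)=\sigma\,y^\top S^{-1/2}y/2$, $\sigma_\star=\operatorname{tr}(S^{1/2})/d$ and $H=d$. For $d\ge5$,
$$n^{2/d}(\hat\sigma_n-\sigma_\star)\to-\frac{\pi\kappa_{2,d}}d\Big(1-\frac2d\Big)^{-d/2}(\det S)^{1/(2d)}.$$

## 4 Discussion

Minimizing over a finite-dimensional model does not remove the curse of dimensionality. At order two it doubles the exponent and leaves a bias with an explicit form. At other orders it gains nothing in the worst case.

We have not determined the exact rate for $p\ne2$ and a fixed smooth density. We expect $\max(n^{-1/2},n^{-2/d})$, but prove only $o_{\mathbb P}(n^{-1/d})$. A proof would seem to need a sharp quantitative form of Theorem 2.3. For $p\ne2$ we also leave open the plane and misspecified models. The minimum expected Wasserstein estimator of Bernton et al. is not treated here.

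## Appendix A. Preliminary results

Write $r=n^{-1/d}$, $\kappa=\kappa_{p,d}$ and $I(U)=\kappa\int_Uf^{1-p/d}$. Under Assumption 2.4, $I(\mathbb R^d)$ is finite; in case (a) this follows from Hölder's inequality. Let $\Pi$ be a unit Poisson process and $Q_L=(0,L)^d$. For $d\ge3$, the limit
$$\bar c=\lim_{L\to\infty}L^{-d}\,\mathbb E\,\mathcal W_p^p\big(\Pi|_{Q_L},\ L^{-d}\Pi(Q_L)\,\mathrm{Leb}|_{Q_L}\big)$$
exists (Goldman and Trevisan, 2021).

For an open cube $Q$, let $B_Q(\alpha,\beta)$ be the infimum of $\int|x-y|^pd\gamma$ over measures $\gamma$ on $\bar Q\times\bar Q$ whose marginals agree with $\alpha$ and $\beta$ inside $Q$ (Figalli and Gigli, 2010). Mass can always be exchanged with the boundary, so
$$|B_Q(\alpha,\beta)-B_Q(\alpha',\beta')|\le\operatorname{diam}(Q)^p\,\big(|\alpha-\alpha'|(Q)+|\beta-\beta'|(Q)\big).\tag{2}$$
We use two known results.

**Theorem A.1.** Let $d\ge3$ and $p\ge1$.

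1. Under Assumption 2.4, $\limsup_n r^{-p}\,\mathbb EW_n^p\le\bar c\int f^{1-p/d}$. See Goldman et al. (2024, Theorem 1.1), which collects earlier results.
2. We have $L^{-d}\,\mathbb EB_{Q_L}(\mathrm{Leb},\Pi)\to\kappa$, and $0<\kappa\le\bar c<\infty$. See Huesmann and Wachtel (2026, Theorems 1.2 and 2.2).

Since $B_Q$ increases with $Q$, the limit in part 2 holds along real values of $L$. The next lemma is a form of the negative Sobolev bound of Peyre (2018) and Ledoux (2017).

**Lemma A.1.** Let $\Omega\subset\mathbb R^d$ be a bounded convex domain. There is an integral operator $\mathcal K$ with a vector-valued kernel satisfying
$$|K(x,y)|\le\frac{\operatorname{diam}(\Omega)^d}{d\,|\Omega|}\,|x-y|^{1-d},$$
with the following property. If $\rho\ge0$ and $\rho'\ge a>0$ are densities on $\Omega$ of equal mass, and $t$ is any constant, then
$$\mathcal W_p(\rho,\rho')\le p\,a^{1/p-1}\,\|\mathcal K(\rho-\rho'+t)\|_{L^p(\Omega)}.$$

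*Proof.* Integrating $\nabla\phi$ along the rays from $y$ gives the usual representation
$$\phi(y)-|\Omega|^{-1}\int_\Omega\phi=\int_\Omega K(x,y)\cdot\nabla\phi(x)\,dx,$$
with the stated bound on $K$. Thus $j=\mathcal K(\rho-\rho'+t)$ satisfies $\int\phi\,(\rho-\rho')=\int\nabla\phi\cdot j$. For $p=1$, duality concludes. For $p>1$, the path $s\rho'+(1-s)\rho\ge sa$ solves the continuity equation with flux $\pm j$. Its $\mathcal W_p$-speed is at most $(sa)^{1/p-1}\|j\|_{L^p}$, and we integrate over $s\in(0,1)$. ∎

**Lemma A.2.** For $d\ge3$ and $p\ge1$, we have $\bar c=\kappa$.

We cut off an equivariant coupling smoothly, and use the ergodic theorem to show that the resulting defect is cheap to repair. This is a classical device in homogenization (Jikov et al., 1994). Goldman et al. (2024) use a cut-off together with a stability inequality specific to $p=2$.

*Proof.* Fix a small $\delta>0$ and an equivariant coupling $q=dx\,q_x(dy)$ of Lebesgue measure and $\Pi$, with mean cost at most $\kappa+\delta$. Replace $q$ by its conditional expectation given $\Pi$. Then average it with the coupling obtained by reflecting $\Pi$ through the origin, applying $q$, and reflecting back. Neither step changes the mean cost. Now the field
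$$m(x)=\int(y-x)\,q_x(dy)$$
is stationary, ergodic and centered. If $Z$ has law $\mathbb Eq_0$, then $\mathbb E|Z|^p\le\kappa+\delta$.

Let $L$ be an integer and $Q=Q_L$. Take $\chi_0\in C_c^\infty(Q_1)$ with values in $[0,1]$, equal to one on $[\delta,1-\delta]^d$, and put $\chi=\chi_0(\cdot/L)$. Below, $C$ does not depend on $\delta$. We couple $\Pi|_Q$ with a density $\rho$ on $Q$, in three parts.

1. The plan $1_Q(x)\chi(y)\,q(dx,dy)$ has expected cost at most $(\kappa+\delta)L^d$. Its first marginal is $\rho_1(x)=\int\chi\,dq_x$.
2. The rest of $\chi\Pi$ is coupled by $q$ to points outside $Q$, hence at distance at least $c_\delta L$. Its expected mass is at most $L^d\,\mathbb P(|Z|\ge c_\delta L)=o(L^{d-p})$. We couple it to a constant density on $Q$, at expected cost $o(L^d)$.
3. Each atom of $(1-\chi)\Pi|_Q$ is spread uniformly over the unit lattice cube that contains it. This gives a density $\rho_3$, at expected cost at most $C\delta L^d$.

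Up to an additive constant, $\rho=g+g'$, where
$$g=(\rho_1-\chi)+\big(\mathbb E\rho_3-(1-\chi)\big),\qquad g'=\rho_3-\mathbb E\rho_3.$$

Consider $g$ first. By Taylor's formula,
$$Lg(Lv)=\nabla\chi_0(v)\cdot m(Lv)+a_L(v)+b_L(v),\qquad v\in Q_1.$$
Here $a_L$ is deterministic, uniformly bounded, and has zero mean on each lattice cube of side $1/L$. Also $\mathbb E|b_L(v)|^p\le C_\delta\,\mathbb E\min(|Z|,|Z|^2/L)^p\to0$.

For $k\in L^1(Q_1)$, Minkowski's inequality bounds the $L^p(\mathbb P)$ norm of $\int k(v)\,Lg(Lv)\,dv$ by $C_\delta\|k\|_{L^1}$. This norm tends to zero, by the mean ergodic theorem and approximation by step functions. By scaling, $\mathcal Kg(Lw)$ is such an integral, with $k=K(w,\cdot)$ the kernel of the unit cube. Dominated convergence in $w$ gives $\mathbb E\|\mathcal Kg\|_{L^p}^p=o(L^d)$.

Next, $g'=\sum_BX_B1_B$, where $B$ runs over the unit lattice cubes that meet the layer $\{\chi<1\}$. The $X_B$ are independent and centered, with uniformly bounded moments. We have $|\mathcal K1_B(x)|\le C(1+\operatorname{dist}(x,B))^{1-d}$. The Marcinkiewicz–Zygmund inequality gives
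$$\mathbb E|\mathcal Kg'(x)|^p\le C\Big(\sum_B|\mathcal K1_B(x)|^2\Big)^{p/2}\le C\big(1+\operatorname{dist}(x,\{\chi<1\})\big)^{-(d-2)p/2}.$$
Since $d\ge3$, it follows that $\mathbb E\|\mathcal Kg'\|_{L^p}^p\le C\delta L^d+o(L^d)$.

The mean of $\rho$ on $Q$ is $\Pi(Q)/L^d$. The event that it is less than $1/2$ has exponentially small probability, and contributes $o(1)$ to the expected cost. Outside this event, apply Lemma A.1 to $\rho$ and its mean. The triangle inequality then gives
$$\bar c^{\,1/p}\le(\kappa+C\delta)^{1/p}+C\delta^{1/p}.$$
Let $\delta\to0$. ∎

The next lemma localizes the lower bound of Barthe and Bordenave (2013).

**Lemma A.3.** Let $d\ge3$, let $U$ be a bounded Borel set with $I(U)<\infty$, and let $\varepsilon>0$. There are $R,\alpha>0$ such that the following holds with probability tending to one. Every measure $\gamma$ whose marginals are within $\alpha$ of $\mu_\star$ and $\hat\mu_n$ in total variation satisfies
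$$\int1\{x\text{ or }y\text{ is within }Rr\text{ of }U\}\,\min(|x-y|,Rr)^p\,d\gamma\ \ge\ r^p\,(I(U)-\varepsilon).$$

*Proof.* Let $\ell=Lr$, $Q^w=w+(0,\ell)^d$ and $R=2\sqrt dL$. Define
$$X(\nu,\nu')=\ell^{-d}\int_UB_{Q^w}(\nu,\nu')\,dw.$$

Let $\gamma$ have marginals $\nu,\nu'$. Keep the pairs with at least one endpoint in $Q^w$, and clip the segment $[x,y]$ to $\bar Q^w$. This gives a competitor for $B_{Q^w}$. The length $s_w$ of $[x,y]\cap Q^w$ satisfies
$$s_w\le\min(|x-y|,\sqrt d\,\ell),\qquad\ell^{-d}\int_{\mathbb R^d}s_w\,dw=|x-y|.$$
A given pair is kept only for $w$ in a set of volume at most $2\ell^d$. Hence the integral in the statement is at least $X(\nu,\nu')$. By (2), this is at least $X(\mu_\star,\hat\mu_n)-C\alpha\ell^p$.

Now rescale lengths by $1/r$ and masses by $n$ around $w$. For almost every $w$, Lebesgue's differentiation theorem shows that $\mu_\star$ converges on $Q_L$ to $f(w)\mathrm{Leb}$ in total variation. The law of the rescaled sample then converges in total variation to that of a Poisson process $\Pi_{f(w)}$ of intensity $f(w)$. By (2) and Fatou's lemma,
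$$\liminf_nr^{-p}\,\mathbb EX(\mu_\star,\hat\mu_n)\ge\int_UL^{-d}\,\mathbb EB_{Q_L}\big(f(w)\mathrm{Leb},\Pi_{f(w)}\big)\,dw.$$
By scaling and Theorem A.1, the integrand tends to $\kappa f(w)^{1-p/d}$ on $\{f>0\}$ as $L\to\infty$. By Fatou's lemma again, the right side exceeds $I(U)-\varepsilon/3$ for some $L$.

Changing one observation changes $X(\mu_\star,\hat\mu_n)$ by at most $C\ell^p/n$, by (2). The Efron–Stein inequality shows that $r^{-p}X(\mu_\star,\hat\mu_n)$ has variance $O(1/n)$. Finally, take $\alpha$ small. ∎

**Proof of Theorem 2.3.** Lemma A.3 with large $U$ gives $r^{-p}W_n^p\ge I(\mathbb R^d)-o_{\mathbb P}(1)$. Theorem A.1 and Lemma A.2 give $\limsup r^{-p}\,\mathbb EW_n^p\le I(\mathbb R^d)$. For non-negative variables, these two bounds imply convergence in $L^1$. ∎

## Appendix B. Proofs: order two

### B.1 Rate of convergence

For $v\in\mathcal B$, define
$$D_v(x,y)=v(y)-v(x)-\nabla v(x)\cdot(y-x),\qquad R_n(v)=\min_\pi\int D_v\,d\pi,$$
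where $\pi$ ranges over the couplings of $\mu_\star$ and $\hat\mu_n$. Since $|D_v|\le\frac12\|v\|\,|x-y|^2$, we have $R_n(v)\le\frac12\|v\|W_n^2$.

Write $M_n(\theta)=\frac12\mathcal W_2^2(\hat\mu_n,\mu_\theta)$ and $\psi_\theta=|y|^2/2-u_\theta$. The following identity also underlies the stability bounds of Manole et al. (2024).

**Lemma B.1.** For $\theta$ near $\theta_\star$,
$$M_n(\theta)=M(\theta)+\int\psi_\theta\,d(\hat\mu_n-\mu_\star)+R_n(u_\theta).$$

*Proof.* Expanding the squares gives
$$\tfrac12|\nabla u_\theta(x)-y|^2=\tfrac12|\nabla u_\theta(x)-x|^2+\psi_\theta(y)-\psi_\theta(x)+D_{u_\theta}(x,y).$$
The function $u_\theta$ is strongly convex. So $\nabla u_\theta$ is an optimal map, and the first term on the right integrates to $M(\theta)$. The couplings of $\mu_\theta$ and $\hat\mu_n$ are the images under $(\nabla u_\theta,\mathrm{id})$ of the couplings of $\mu_\star$ and $\hat\mu_n$. Integrate and minimize. ∎

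**Proof of Theorem 2.1.** Put $Z_n=\int\Phi\,d(\hat\mu_n-\mu_\star)$ and $S_n(h)=R_n(u+h\cdot\Phi)$. The function $\Phi$ grows at most quadratically, so $\sqrt nZ_n\Rightarrow\mathcal N(0,\Sigma)$.

For $v\in\mathcal B$, we have $|D_v|\le\|v\|D_u/a$. Therefore
$$|S_n(h)-S_n(0)|\le C|h|W_n^2,\qquad|R_n(u_{\theta_\star+h})-S_n(h)|\le C|h|^2W_n^2.$$
Taylor's formula along an optimal coupling gives $|\int v\,d(\hat\mu_n-\mu_\star)|\le C\|v\|(W_n+W_n^2)$. Apply this to $v=u_{\theta_\star+h}-u-h\cdot\Phi$. By Lemma B.1, for any random $h=o_{\mathbb P}(1)$,
$$M_n(\theta_\star+h)-M_n(\theta_\star)=\tfrac12h^\top Hh-h\cdot Z_n+S_n(h)-S_n(0)+o_{\mathbb P}(|h|^2).\tag{3}$$
At $\hat h=\hat\theta_n-\theta_\star=o_{\mathbb P}(1)$ the left side is non-positive. Hence $\hat h=O_{\mathbb P}(|Z_n|+W_n^2)$, which is the first claim.

Suppose now that $\hat h$ and some $Y_n$ are $O_{\mathbb P}(\delta_n)$, where $\delta_n\to0$. Suppose also that, for $h=O_{\mathbb P}(\delta_n)$, the right side of (3) equals $\frac12h^\top Hh-h\cdot Y_n+o_{\mathbb P}(\delta_n^2)$. Comparing its values at $\hat h$ and at $H^{-1}Y_n$ gives
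$$\hat h=H^{-1}Y_n+o_{\mathbb P}(\delta_n).\tag{4}$$
If $W_n^2=o_{\mathbb P}(n^{-1/2})$, this applies with $Y_n=Z_n$ and $\delta_n=n^{-1/2}$. ∎

### B.2 Asymptotic distribution

**Lemma B.2.** Let $d\ge4$ and $p=2$, and let Assumption 2.4 hold. If $v\in\mathcal B$ and $D^2v\succeq aI$ with $a>0$, then in probability
$$r^{-2}R_n(v)\to\frac\kappa2\int(\det D^2v)^{1/d}f^{1-2/d}\,dy.$$

*Proof.* Put $A(y)=\frac12D^2v(y)$ and $|z|_A^2=z^\top Az$. Then $D_v(x,y)=|x-y|^2_{A(\xi)}$ for some $\xi\in[x,y]$. Mapping the data by a constant matrix $A^{1/2}$ multiplies $\int f^{1-2/d}$ by $(\det A)^{1/d}$. Let $J$ denote the claimed limit, and fix $\varepsilon>0$.

*Lower bound.* By continuity of $A$, we can choose finitely many compact sets $U_j\subset\mathcal Y$, positive definite matrices $A_j$, and $\delta>0$ such that:

- the $2\delta$-neighborhoods of the $U_j$ in $\mathcal Y$ are disjoint;
- $A_j\preceq A$ on the $j$-th neighborhood;
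- $\sum_j(\det A_j)^{1/d}I(U_j)\ge J-\varepsilon$.

For each $j$, apply Lemma A.3 after mapping by $A_j^{1/2}$, and sum over $j$. For large $n$, a pair with $|x-y|\le\delta$ enters at most one integral, where it contributes at most $|x-y|^2_{A_j}\le D_v(x,y)$. Any other pair contributes $O(r^2)$ in total, which is again at most $D_v(x,y)$. Hence $r^{-2}R_n(v)\ge J-2\varepsilon$ with probability tending to one.

*Upper bound.* Cut a large cube into cubes $K_1,K_2,\dots$ of diameter at most $\delta$, and let $K_0$ be its complement. In case (b) take $\mu_\star(K_0)=0$. Discard the sets of zero mass. Let $A_j$ be a value of $A$ on $K_j\cap\mathcal Y$ for $j\geq1$, and let $A_0=\|v\|I$. For small $\delta$,
$$D_v(x,y)\le(1+\varepsilon)|x'-y|_{A_j}^2+C_\varepsilon|x-x'|^2\qquad(x\in\mathcal Y,\ \ x',y\in K_j\cap\mathcal Y).\tag{5}$$
For $j\ge1$ this follows from continuity if $|x-y|\le2\delta$, and from $|x-x'|\ge|x-y|/2$ otherwise. For $j=0$ it follows from $D_v\le\frac12\|v\||x-y|^2$.

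Let $\tilde\mu=\sum_j\hat\mu_n(K_j)\,\mu_\star(\cdot\mid K_j)$. We claim that $\mathbb E\mathcal W_2^2(\mu_\star,\tilde\mu)=o(r^2)$.

- In case (a), $d\ge5$ and $\mathcal W_2^2(\mu_\star,\tilde\mu)\le2\int|y|^2\,d|\mu_\star-\tilde\mu|$, which has mean $O(n^{-1/2})$.
- In case (b), the operator $\mathcal K$ is bounded on $L^2$, so Lemma A.1 gives a mean of order $1/n$.

Couple $\tilde\mu$ and $\hat\mu_n$ within each $K_j$, optimally for the cost $|\cdot|^2_{A_j}$. Given the counts, the observations in $K_j$ are i.i.d. from $\mu_\star(\cdot\mid K_j)$. The image of this law under $A_j^{1/2}$ satisfies Assumption 2.4. Glue this coupling to an optimal coupling of $\mu_\star$ and $\tilde\mu$. By (5) and Theorem 2.3,
$$\limsup_nr^{-2}\,\mathbb ER_n(v)\le(1+\varepsilon)\sum_j(\det A_j)^{1/d}I(K_j).$$
The right side can be made arbitrarily close to $J$. Together with the lower bound, this proves the lemma. ∎

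**Proof of Theorem 2.2.** If $d\le3$, Assumption 2.4(b) holds. Appending independent uniform coordinates if $d<3$, Theorem 2.3 gives $W_n^2=O_{\mathbb P}(n^{-2/3})$. So Theorem 2.1 applies.

Let $d\ge4$. The function $s_n=r^{-2}S_n$ is concave, as a minimum of affine functions of $h$. By Lemma B.2, it converges pointwise in probability near zero to
$$s(h)=\frac\kappa2\int\det\big(D^2(u+h\cdot\Phi)\big)^{1/d}f^{1-2/d}\,dy.$$
The function $s$ is differentiable, with $\nabla s(0)=b$. By concavity, the convergence is uniform on a smaller ball (Pollard, 1991). For a unit vector $e$ and $0<t\le\tau$,
$$\frac{s_n(\tau e)-s_n(0)}\tau\le\frac{s_n(te)-s_n(0)}t\le\frac{s_n(0)-s_n(-\tau e)}\tau.$$
Let $n\to\infty$ and then $\tau\to0$. For any random $h=o_{\mathbb P}(1)$, we obtain
$$S_n(h)-S_n(0)=r^2\,h\cdot b+o_{\mathbb P}(r^2|h|).$$
Theorems 2.1 and 2.3 give $\hat h=O_{\mathbb P}(r^2)$. Thus (4) holds with $Y_n=Z_n-r^2b$ and $\delta_n=r^2$. It remains to note that $r^2=n^{-1/2}$ for $d=4$, and that $Z_n=o_{\mathbb P}(r^2)$ for $d\ge5$. ∎

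## Appendix C. Proofs: other orders

### C.1 A fixed model

We show that the optimal plans at $\theta_\star$ and at $\hat\theta_n$ almost coincide. The argument is a quantitative version of the averaging by which Huesmann and Sturm (2013) prove uniqueness.

**Proof of Theorem 2.4.** Write $I=I(\mathbb R^d)$. Call a sequence of random plans *admissible* if its marginals are within $o_{\mathbb P}(1)$ of $\mu_\star$ and $\hat\mu_n$ in total variation. By Lemma A.3,
$$\text{an admissible sequence costs at least }r^p(I-o_{\mathbb P}(1)).\tag{6}$$

Let $\pi$ and $\pi'$ be optimal plans from $\mu_\star$ and from $\mu_{\hat\theta_n}$ to $\hat\mu_n$. Both are admissible, by consistency and Assumption 2.5. Both cost at most $r^p(I+o_{\mathbb P}(1))$, by Theorem 2.3 and the definition of $\hat\theta_n$.

For $i\ne j$, the function $\Gamma_{ij}(x)=|x-y_i|^p-|x-y_j|^p$ is analytic and non-constant on the connected set $\mathbb R^d\setminus\{y_i,y_j\}$. Its level sets are therefore null. By duality, $\pi$ and $\pi'$ are induced by maps $T$ and $T'$. Put $g=\min(f,f_{\hat\theta_n})$. We claim that
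$$\int_{\{T\ne T'\}}g\to0\quad\text{in probability}.\tag{7}$$

Otherwise, along a subsequence, this integral exceeds some $\delta>0$ with probability at least $\delta$. Given $R$, call an observation *regular* if no other observation lies within $r/R$ of it, and at most $R^{d+1}$ others lie within $2Rr$. By Markov's inequality and Lebesgue's differentiation theorem, the expected fraction of irregular observations is asymptotically at most $2\int\min(1,Cf/R)f$. This is small for large $R$.

Using also the cost bounds, we can fix $R$ such that, with probability at least $\delta/2$, the set
$$G=\{x:\ Tx\ne T'x,\ \ Tx\text{ regular},\ \ f(x)\le R,\ \ |Tx-x|\le Rr,\ \ |T'x-x|\le Rr\}$$
has $g$-mass at least $\delta/2$. Let $G_{ij}=G\cap\{T=y_i,\,T'=y_j\}$. At most $nR^{d+1}$ of these sets are non-empty, and each has mass at most $1/n$. So at least $\delta n/4$ of them have mass at least $\delta/(4nR^{d+1})$.

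The plan $(\pi+\pi')/2$ contains the part that splits the mass $g\,dx$ on $G_{ij}$ equally between $y_i$ and $y_j$. Let $m$ be a median of $\Gamma_{ij}$ under this mass. Send instead the half $\{\Gamma_{ij}<m\}$ to $y_i$, and the other half to $y_j$. The marginals do not change, and the cost falls by
$$\frac12\int_{G_{ij}}|\Gamma_{ij}-m|\,g.$$

In units of $r$, the set $G_{ij}$ lies in the ball of radius $R$ around $y_i$, and $1/R\le|y_i-y_j|\le2R$. By compactness, the volume of $\{|\Gamma_{ij}-m|\le s\}$ in this ball tends to zero with $s$, uniformly in $y_j-y_i$ and $m$. Since $g\le R$ on $G$, each of the $\delta n/4$ sets saves at least $c\,r^p/n$, with $c=c(R,\delta,p,d)$. The total saving is at least $c\delta r^p/4$. This contradicts (6) and proves (7).

By (7), the plan $\gamma=(\mathrm{id},T)_\#(g1_{\{T=T'\}})$ is admissible. It is dominated by both $\pi$ and $\pi'$. By (6), each of $\pi-\gamma$ and $\pi'-\gamma$ costs $o_{\mathbb P}(r^p)$. For a 1-Lipschitz function $\phi$,
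$$\int\phi\,d(\mu_\star-\mu_{\hat\theta_n})=\int(\phi(x)-\phi(y))\,d(\pi-\pi')\le\int|x-y|\,d(\pi-\gamma)+\int|x-y|\,d(\pi'-\gamma).$$
By Hölder's inequality, $\mathcal W_1(\mu_\star,\mu_{\hat\theta_n})=o_{\mathbb P}(r)$. Assumption 2.5 concludes. ∎

### C.2 The worst case

In the location model with data from $\mu$, define the gain
$$G_n(\mu)=\mathcal W_p(\hat\mu_n,\mu)-\inf_\theta\mathcal W_p(\hat\mu_n,\mu_\theta).$$
The objective is 1-Lipschitz in $\theta$. Moreover, samples from $\mu$ and $\mu'$ can be drawn in pairs from an optimal coupling. These two facts give
$$|\hat\theta_n|\ge G_n(\mu),\qquad\mathbb E|G_n(\mu)-G_n(\mu')|\le4\,\mathcal W_p(\mu,\mu').\tag{8}$$
So we may construct convenient singular distributions and smooth them afterwards.

Let $U$ be a finite union of cubes, and let $\lambda$ be its uniform distribution. Given an integer $N$, put $\ell=(N|U|/n)^{1/d}$. The *cells* are the cubes of a grid of mesh $\ell$ that lie in $U$. Each has mass $N/n$, and together they have mass $1-o(1)$.

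**Lemma C.1.** Let $d\ge3$ and $p\ne2$, and suppose that $\mathcal W_p(\hat\lambda_n,\lambda)=O_{\mathbb P}(r)$ for samples from $\lambda$. For every $\eta>0$ there are $N$, $c>0$ and maps $T_n$, which send each cell into itself and fix all other points, such that $\mu=(T_n)_\#\lambda$ satisfies
$$\liminf_n\ \mathbb P\big(G_n(\mu)\ge cr\big)\ge1-\eta.$$

*Proof.* Measure lengths in units of $\ell$, and multiply masses by $n$. A cell then has side one and mass $N$, and an observation has mass one. We take the centers of the cells in $\mathbb Z^d$. Let $\pi$ be an optimal plan from $\mu$ to $\hat\mu_n$. We say that $x$ *feeds* $y$ if $(x,y)\in\operatorname{supp}\pi$.

**Step 1: a cost bound.** Suppose that each cell is cut into $J$ parallel slabs, and that $T_n$ maps each slab into a set of diameter at most $\delta_0$. Push an optimal coupling of $\lambda$ and $\hat\lambda_n$ forward by $(T_n,T_n)$.

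Fix $\xi\in(0,1)$. A pair of length at most $\xi$ whose source lies in a slab, farther than $\xi$ from its boundary, now costs at most $\delta_0^p$. Any other pair costs at most $C(1+|x-y|^p)$. In the present units, the original coupling costs at most $C_\eta N^{-p/d}n$, with probability at least $1-\eta$. The new cost is then at most
$$\big(\delta_0^p+CJ\xi+CC_\eta\,\xi^{-p}N^{-p/d}+o(1)\big)\,n.$$
So, given $J$ and $\beta\in(0,1)$, for all large $N$ and then all large $n$, with probability at least $1-\eta$,
$$\int|x-y|^p\,d\pi\le(\delta_0^p+\beta)\,n.\tag{9}$$
We work on this event. In each case below we find a translation of $\mu$ that lowers the cost by $cn$. Since the cost is $O(n)$, this proves the lemma.

**Step 2: the case $p>1$.** We construct many optimal plans, with different derivatives under translation.

Let $\delta=1/100$, and let $k\ge200$ be odd. In coordinates centered in the cell, place three *light* atoms:
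$$o=\tfrac14e_1+\delta e_3\ \text{ of mass }\tfrac12,\qquad y_\pm=o\pm\tfrac\delta2e_2\ \text{ of mass }\tfrac14\text{ each}.$$
Share the remaining mass $N-1$ equally among *heavy* atoms, placed at the points of $k^{-1}\mathbb Z^d$ in the cell that lie on the $d$ coordinate axes. Step 1 applies with $\delta_0=0$ and $J=d(k-1)+4$.

The *neighborhood* of a cell consists of the grid cubes whose centers are within $\ell^\infty$-distance $d+2$ of its center. Call the cell *good* if:

- its neighborhood consists of cells, and every heavy atom in them feeds itself;
- there is exactly one observation at each of $y_+$ and $y_-$, and none at $o$.

The fraction of cells with the second property tends in probability to $e^{-1}/16$, by the Poisson approximation and the Efron–Stein inequality. A heavy atom that does not feed itself incurs a cost of at least $(2k)^{-p}(N-1)/J$. By (9), there are at most $C_k\beta n/N$ such atoms. Taking $\beta$ small, given $k$, we obtain at least $cn/N$ good cells.

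Fix a good cell, and let $\mathcal G$ be the set of heavy atoms in its neighborhood. Any two of them are joined within $\mathcal G$ by at most $C_dk$ steps of length $1/k$. Such a chain costs at most $\omega=C_dk^{1-p}$. Since $p>1$, we can fix $k$ at the outset so that $\omega\le(\delta/2)^p$. Apply cyclical monotonicity along a chain from $g$ to $g'$, where $g,g'\in\mathcal G$. We get
$$|v-y|^p\le|v-g|^p+\omega+|g'-y|^p\qquad\text{if }v\text{ feeds }y,\tag{10}$$
$$|x-w|^p+|g-y|^p\le|x-y|^p+\omega+|g'-w|^p\qquad\text{if }x\text{ feeds }w\text{ and }g\text{ feeds }y.\tag{11}$$

We need one geometric fact. Let $y$ be a light atom of the cell, and let $v\in\operatorname{supp}\mu$ satisfy $|v-y|\ge10\delta$. Then
$$|v-g|\le|v-y|-8\delta\quad\text{for some }g\in\mathcal G.\tag{12}$$
Indeed, if $|v-y|\ge1+\sqrt d/2$, take the integer point nearest to the point of $[y,v]$ at distance $1+\sqrt d/2$ from $y$. Otherwise $v$ lies in the neighborhood, where every atom is within $2\delta$ of a heavy atom.

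Suppose that such a $v$ feeds $y_\pm$. Use (10) and (12), with $g'$ within $2\delta$ of $y_\pm$. This gives $(8\delta)^p\le\omega+(2\delta)^p$, which is false. So $y_\pm$ are fed only by the three light atoms and by heavy atoms on the $e_1$-axis of the cell. The light atoms have total mass one, so some heavy atom $g$ on that axis feeds some $y\in\{y_+,y_-\}$.

Suppose next that $o$ feeds some $w\ne y_\pm$. There is $g'\in\mathcal G$ with $|g'-w|\le|o-w|$: use (12), or take $g'=w$ if $|o-w|<10\delta$. Then (11) gives $\delta^p\le(\delta/2)^p+\omega$, which is false. So $o$ feeds only $y_+$ and $y_-$.

One of these two points receives at least $1/4$ from $o$. The other receives at most $1/4$ from $o$ and at most $1/2$ from the atoms $y_\pm$, hence at least $1/4$ from the axis. Exchange the destinations of these two masses of $1/4$. Both $o$ and the axis are equidistant from $y_+$ and $y_-$, so the plan remains optimal. Now consider
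$$F(\pi)=\int p\,|x-y|^{p-2}(x-y)\cdot e_2\,d\pi.$$
Per unit of mass exchanged, $F$ changes by $\pm p\delta\,\big((\delta/2)^{p-2}-D^{p-2}\big)$, where $D\ge\delta$ is the distance from the heavy atom to $y_\pm$. Because $p\ne2$, the bracket has constant sign and is bounded away from zero.

Exchanges in different cells do not interfere. Performing all those that increase $F$, or all those that decrease it, gives two optimal plans whose values of $F$ differ by at least $cn/N$. One of them, again denoted $\pi$, has $|F(\pi)|\ge cn/(2N)$. By Taylor's formula and (9), for $|t|\le1$,
$$\int|x+te_2-y|^p\,d\pi\le\int|x-y|^p\,d\pi+tF(\pi)+C|t|^{\min(p,2)}n.$$
Take $|t|$ to be a small constant, with sign opposite to that of $F(\pi)$.

**Step 3: the case $p=1$.** We use the asymmetry of nearest neighbors under a skewed law.

Let $\nu$ be the law of $e^{-RV}$, with $V$ uniform on $[0,1]$. Let $t\sim\nu$, and let $S$ be an independent Poisson process of intensity $\nu/2$. When $S\ne\emptyset$, let $s^*$ be its point nearest to $t$.

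Given $|S|=k\geq1$, the $k+1$ points are i.i.d. With probability tending to one as $R\to\infty$, the ratios of consecutive order statistics all exceed two. In that case each point except the smallest has its nearest neighbor below it. So the conditional mean of $\operatorname{sign}(t-s^*)$ tends to $(k-1)/(k+1)$. Fix $R$ such that $\mathbb E[\operatorname{sign}(t-s^*);\,S\ne\emptyset]>0$. Define
$$\Delta(t,S)=\max\big\{|t-\tau-s|-|t-s|:\ s\in S,\ \ |t-s|\le|t-s^*|+\zeta\big\},$$
and $\Delta(t,\emptyset)=0$. Then $|\Delta|\le\tau$. By dominated convergence, we can fix $\tau\in(0,1)$ and then $\zeta>0$ such that $\mathbb E\Delta=-\gamma<0$.

Let $\delta_0\le1/4$. In each cell, take $2N$ equally spaced points $z$ on the circle of radius $\delta_0/4$ about its center, in the $(e_1,e_2)$-plane. To each attach a *site*, carrying mass $1/2$ distributed as $z+\varepsilon te_3$ with $t\sim\nu$. Here $\varepsilon\le\delta_0/2$ will be chosen last. Step 1 applies with $J=1$, uniformly in $\varepsilon$.

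A pair joining a cell to its exterior has length at least $1/4$. By (9), such pairs have total mass at most $\beta'n$, where $\beta'=4(\delta_0+\beta)$. Choose $\delta_0$ and $\beta$ so that $4\beta'\le\gamma/4$, and fix $N$. Let $\sigma$ be the least distance between two of the points $z$.

Call a site *spoiled* if one of its observations receives mass at least $1/2$ from outside the cell. There are at most $2\beta'n$ spoiled sites, so they carry mass at most $\beta'n$. Every observation $y$ in an unspoiled site is fed by some $x'$ from another site of the same cell, because its own site has mass only $1/2$.

Suppose that $x$ lies in the same site as such a $y$, and feeds $w$ in the same cell. Cyclical monotonicity gives
$$|x-w|+|x'-y|\le|x-y|+|x'-w|.$$
No three points of a circle are collinear. So, for small $\varepsilon$, this inequality forces $w$ to lie in the site of $x$. Then $|x'-w|-|x'-y|\le\varepsilon^2/(2\sigma)$, whence $|x-w|\le|x-y|+\varepsilon\zeta$ for small $\varepsilon$. This holds for every observation $y$ in the site.

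Now translate $\mu$ by $-\tau\varepsilon e_3$, keeping the plan $\pi$. Let $(x,w)$ be a pair with $x=z+\varepsilon te_3$, and let $S$ be the set of heights of the observations in the site of $x$, in units of $\varepsilon$. The length of the pair increases by at most:

- $\varepsilon\Delta(t,S)$, if the site is unspoiled, $S\ne\emptyset$ and $w$ is in the cell;
- $2\varepsilon^2/\sigma$, if $S=\emptyset$ and $w$ is in the cell;
- $\varepsilon\Delta(t,S)+2\varepsilon$ in the remaining cases, which have mass at most $2\beta'n$.

Sources outside the cells contribute $o(n)$. By the Poisson approximation and the Efron–Stein inequality, the sum over sites of $\frac12\int\Delta(t,S)\,\nu(dt)$ equals $-\gamma n+o_{\mathbb P}(n)$. The total change of cost is therefore at most
$$\varepsilon n\,\big(-\gamma+4\beta'+2\varepsilon/\sigma+o_{\mathbb P}(1)\big).$$
For small $\varepsilon$, this is less than $-\varepsilon\gamma n/2$ with probability tending to one. ∎

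**Proof of Theorem 2.5.** *Part 1.* Divol (2021) proves $\mathbb E\mathcal W_p(\hat\mu_n,\mu)\le Cr$ on the flat torus, for $d\ge3$ and densities between two given positive constants. Extending a density by reflection and folding back gives the same bound on $\mathcal F_\Lambda$. Since $\mathcal W_p(\mu_\theta,\mu)=|\theta|$, the upper bound follows from (1).

For the lower bound, apply Lemma C.1 with $U=[0,1]^d$ and $\eta=1/4$. Let $1/\xi$ be a large integer. Within each cell, average $\mu$ over subcubes of side $\xi\ell$. Then mix the result with $\lambda$, giving $\lambda$ the weight $\xi^p$. The resulting distribution $\mu'$ has a density between $\xi^p$ and $\xi^{-d}$, and $\mathcal W_p(\mu,\mu')\le2\sqrt d\,\xi\ell$. By (8) and Markov's inequality, a fixed small $\xi$ gives $\mathbb P(G_n(\mu')\ge cr/2)\ge1/2$ for all large $n$. The first bound in (8) concludes.

*Part 2.* Uniform distributions on finite unions of cubes are $\mathcal W_p$-dense among distributions on $[0,1]^d$. For $d>2p$, they satisfy the hypothesis of Lemma C.1, by Theorem A.1.

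Given such a $\lambda_j$, the lemma provides $c_j>0$, an arbitrarily large $n_j$, and a distribution $\nu_j$ arbitrarily close to $\lambda_j$, such that
$$\varepsilon_{n_j}\le c_j/2,\qquad\mathbb P\big(G_{n_j}(\nu_j)\ge c_jn_j^{-1/d}\big)\ge1-2^{-j}.$$
Put $t_j=2^{-j}c_jn_j^{-1/d}$. Choose $\lambda_{j+1}$ so close to $\nu_j$, and then $n_{j+1}>n_j$ so large, that
$$\mathcal W_p(\nu_j,\nu_{j+1})\le2^{-j}\min_{i\le j}t_i.$$
The $\nu_j$ converge to some $\mu$ with $\mathcal W_p(\mu,\nu_j)\le t_j$. By (8) and Markov's inequality, samples from $\mu$ satisfy
$$\mathbb P\big(|\hat\theta_{n_j}|\ge\varepsilon_{n_j}n_j^{-1/d}\big)\ge1-9\cdot2^{-j}.\qquad∎$$

## Appendix D. Checking the assumptions

Assumption 2.2 holds with quadratic potentials whenever $\mu_\star$ has a finite fourth moment and $\mu_\theta$ is the law of $m(\theta)+A(\theta)y_1$, with $m$ and $A$ of class $C^2$ and $A$ symmetric positive definite. This covers well-specified location-scale families, and smooth Normal models fitted to Normal data. For general smooth models, the potentials need not be computed.

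**Proposition D.1.** Let the model be well-specified and satisfy Assumption 2.1. Suppose that $(\theta,y)\mapsto f_\theta(y)$ is smooth and positive on the closure of a fixed smooth bounded convex domain, and that the functions $\dot f_j=\partial_{\theta_j}f_\theta|_{\theta_\star}$ are linearly independent. Let $\Phi_j$ solve
$$-\operatorname{div}(f\nabla\Phi_j)=\dot f_j$$
with homogeneous Neumann boundary conditions. Then the conclusions of Theorems 2.1 and 2.2 hold, with $u=|y|^2/2$ and $H_{ij}=\int\nabla\Phi_i\cdot\nabla\Phi_j\,f$.

*Proof.* The functions $\Phi_j$ are smooth up to the boundary, and $H$ is positive definite by linear independence. So the family $\nu_h=(\mathrm{id}+\nabla(h\cdot\Phi))_\#\mu_\star$ satisfies Assumptions 2.2 and 2.3.

The vector field $f\,\nabla(h\cdot\Phi)/(f+t\,h\cdot\dot f)$ is tangent to the boundary. Its flow over $t\in[0,1]$ carries $f$ to $f+h\cdot\dot f$, and differs from $\mathrm{id}+\nabla(h\cdot\Phi)$ by $O(|h|^2)$. By Lemma A.1, $\mathcal W_2(f+h\cdot\dot f,\,f_{\theta_\star+h})=O(|h|^2)$. Hence $\mathcal W_2(\nu_h,\mu_{\theta_\star+h})=O(|h|^2)$, and
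$$\big|\mathcal W_2^2(\hat\mu_n,\mu_{\theta_\star+h})-\mathcal W_2^2(\hat\mu_n,\nu_h)\big|\le C|h|^2(W_n+|h|).$$
This is absorbed in the remainder of (3), and the rest of Appendix B applies unchanged. ∎
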